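# On the 2n-Conjecture and the Complexity of Equivalence for D0L Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A D0L system generates a sequence of words by iterating a morphism. Equality of two such sequences has been known to be decidable since 1977. The $2n$-conjecture, which dates from the same period, asserts that over an $n$-letter alphabet it is enough to compare the first $2n$ words. In this paper we prove the conjecture, by adapting the dimension argument that gives short counterexamples for weighted automata. First, we represent words as vectors over a skew field, using automata whose costs lie in a free group. Second, we show that each time the space spanned by these vectors fails to detect a difference between two morphisms, a space of Parikh vectors loses a dimension. Finally we deduce that D0L sequence equivalence, with the alphabet as part of the input, is decidable in polynomial time and in randomised **NC**.

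## 1 Introduction

D0L systems originate in Lindenmayer's work on the growth of filamentous organisms [15], and are now a basic object of formal language theory and combinatorics on words [18]. Such a system consists of a morphism $g:\Sigma^*\to\Sigma^*$ and a word $w$, and it generates the sequence $w,g(w),g^2(w),\ldots$. Two systems are called equivalent if they generate the same sequence.

Decidability of equivalence was proved by Čulik and Friš [4]. Ehrenfeucht and Rozenberg gave a second proof [6] and a very large explicit bound on the number of words that need to be compared [7]. By contrast, in the known examples over $n$ letters the first difference occurs after at most about $3n/2$ steps. The *$2n$-conjecture* states that $2n$ words always suffice (see [21, 18]). Karhumäki [12] proved it for $n=2$. For general alphabets, Honkala gave a short decidability proof from Hilbert's basis theorem [9] and a new explicit bound [10]. Ruohonen obtained a bound depending on $n$ alone, and a polynomial-time algorithm for each fixed alphabet [19, 20]. To our knowledge the conjecture has remained open for every $n\ge3$, and no polynomial bound or uniform polynomial-time algorithm was known.

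Our proof shares a dimension argument with the treatment of probabilistic cost automata by Kiefer, Murawski, Ouaknine, Wachter and Worrell [13]. The configurations of these automata span an infinite-dimensional space over $\mathbb Q$. Kiefer et al. change the coefficients so that the dimension becomes the number of states, and then obtain a short counterexample from the ascending-chain argument of Schützenberger and Tzeng [22, 25]. What remains is an identity test on succinctly represented objects. We use a similar chain argument for iterated morphisms, with the number of letters in the role of the number of states.

In Section 3 we attach to each word its vector of Fox derivatives [8]. These are the weights given to the word by two-state automata with noncommuting costs. Over a suitable skew field the vectors lie in a space of dimension $n$. To translate dimensions back into statements about words we use a theorem of Jaikin-Zapirain [11], which settled conjectures of Dicks and Ventura [5] and of Antolín and Jaikin-Zapirain [1].

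In Section 4 we study the set on which two morphisms agree. Unlike linear maps, two morphisms can agree on a spanning set without being equal. We show, under a non-degeneracy condition, that any such difference is visible in the lengths of images. This is the main new step. Its proof is a counting argument on the automaton of overflows, an object that goes back to [4, 6]. We also need a bound on the rank of equalisers, for which we adapt an argument of Logan [16].

In Section 5 we prove the $2n$-conjecture. There are two chains of vector spaces, one ascending and one descending, and each accounts for at most $n$ steps. Rank and abelian rank have been used together in a similar way by Martino and Ventura, to bound chains of subgroups fixed by automorphisms (see the survey [26]). Combining our bound with equality tests for compressed words [17, 14] puts D0L equivalence in **P** and in $\mathbf{coRNC}^2$. The bound also holds for systems with several morphisms, provided that these are non-degenerate.

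It is convenient throughout to regard words as elements of a free group. One routine proof is deferred to the appendix.

## 2 Preliminaries

### 2.1 Free Groups

Fix an alphabet $\Sigma$ with $n\ge1$ letters, and let $F\supseteq\Sigma^*$ be the free group on $\Sigma$. We call the elements of $\Sigma^*$ *positive words*. By a *morphism* we mean a monoid morphism $\Sigma^*\to\Sigma^*$, possibly erasing, and we extend it to an endomorphism of $F$. Let $\ell:F\to\mathbb Z$ be the homomorphism sending every letter to $1$. Let $\pi:F\to\mathbb Z^\Sigma$ be the abelianisation map, so that $\pi(w)$ is the Parikh vector of a positive word $w$.

Every subgroup $H\le F$ is free, and we write $\operatorname{rk}H$ for its rank. Free groups of finite rank are Hopfian: a surjective homomorphism between two of the same rank is injective.

A finitely generated subgroup $H$ has a *Stallings graph* $\Gamma(H)$ [23]. This is a finite connected directed graph with a base vertex $q_0$ and with edges labelled by letters. An $a$-edge traversed backwards reads $a^{-1}$. The graph has the following properties.

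- No two edges with the same label have the same source or the same target.
- The labels of the closed paths at $q_0$ represent exactly the elements of $H$, and each reduced word in $H$ labels such a path.
- Every edge lies on a closed path at $q_0$ whose label is reduced.

For a finite connected graph $G$, put $\beta(G)=|E(G)|-|V(G)|+1$. Then $\operatorname{rk}H=\beta(\Gamma(H))$. In any finite connected labelled graph $G$, the labels of the closed paths at a given vertex form a subgroup of rank at most $\beta(G)$.

**Theorem 1 (Bestvina and Handel [2]).** *The subgroup fixed by an automorphism of a free group of rank $r$ has rank at most $r$.*

### 2.2 Compressed Words

A *straight-line program* is an acyclic context-free grammar with one production for each nonterminal. It generates a single word, whose length can be exponential in the size of the grammar. The class $\mathbf{coRNC}^2$ consists of the problems decided by uniform randomised circuits of polynomial size and depth $O(\log^2)$ that never err on positive instances.

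**Theorem 2 (Plandowski [17]; König and Lohrey [14]).** *Deciding whether two straight-line programs generate the same word is in* **P** *and in* $\mathbf{coRNC}^2$.

The second of these bounds is obtained by polynomial identity testing.

## 3 Automata with Noncommutative Costs

For each $a\in\Sigma$, consider the two-state automaton over the group algebra $\mathbb QF$ with initial vector $(1,0)$, final vector $(0,1)^{\mathsf T}$ and transition matrices
$$M_a(b)=\begin{pmatrix} b&[a=b]\\0&1\end{pmatrix}\qquad(b\in\Sigma).$$
These matrices are invertible, so the automaton assigns a weight $\partial_a x$ to every $x\in F$. This weight is the Fox derivative of $x$ with respect to $a$. The vector $\partial x=(\partial_ax)_{a\in\Sigma}$ satisfies
$$\partial(xy)=\partial x+x\,\partial y,\qquad \partial(x^{-1})=-x^{-1}\partial x,\qquad x-1=\sum_{a\in\Sigma}(\partial_a x)(a-1). \tag{1}$$

Let $\mathcal D\supseteq\mathbb QF$ be the free skew field, that is, the universal field of fractions of $\mathbb QF$ [3]. It is also known as the Linnell division ring of $F$. For $S\subseteq F$, let $V(S)\subseteq\mathcal D^n$ be the left $\mathcal D$-span of $\{\partial x:x\in S\}$. Define the *dimension* and the *closure* of $S$ by
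$$\dim S=\dim_{\mathcal D}V(S),\qquad \operatorname{cl}(S)=\{x\in F:\partial x\in V(S)\}.$$

We use the following consequences of (1) without further comment.

- The set $\operatorname{cl}(S)$ is a subgroup containing $S$, and $\dim\operatorname{cl}(S)=\dim S\le n$.
- If $S$ is contained in a subgroup $L$, then $\dim S\le\operatorname{rk}L$.
- If $x\ne1$, then $\dim\{x\}=1$.
- If $S\subseteq T$ and $\dim S=\dim T$, then $T\subseteq\operatorname{cl}(T)=\operatorname{cl}(S)$.

The next lemma is a form of a classical observation of Takahasi [24].

**Lemma 3.** *Let $S\subseteq F$ be a finite set of dimension $r$, and let $H\supseteq S$ be a subgroup of rank $r$. Then the closed paths at $q_0$ labelled by the reduced words of $S$ traverse every edge of $\Gamma(H)$. Consequently only finitely many subgroups of rank $r$ contain $S$.*

*Proof.* Let $G$ be the subgraph formed by $q_0$ and these paths. Then $r=\dim S\le\beta(G)\le\beta(\Gamma(H))=r$. A connected subgraph with the same value of $\beta$ carries the whole fundamental group. So $G$ contains every reduced closed path at $q_0$, and hence every edge. In particular, the number of edges of $\Gamma(H)$ is at most the total length of the words in $S$. ∎

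Call a finitely generated subgroup $H\le F$ *independent* if $\dim H=\operatorname{rk}H$. This says that the vectors $\partial x$, for $x$ in a basis of $H$, are linearly independent over $\mathcal D$. In [1, 11] the property is called $L^2$-independence.

**Theorem 4 (Jaikin-Zapirain [11]).** *For a finitely generated subgroup $H\le F$ the following are equivalent.*

1. *$H$ is independent.*
2. *$H$ is compressed: $\operatorname{rk}H\le\operatorname{rk}L$ for every subgroup $L$ with $H\le L\le F$.*
3. *$H$ is inert: $\operatorname{rk}(H\cap L)\le\operatorname{rk}L$ for every subgroup $L\le F$.*

We say that an endomorphism $\phi$ of $F$ is *regular on* an independent subgroup $H$ if $\dim\phi(H)=\operatorname{rk}H$. The following proposition collects what we need from Theorem 4. It is proved in Appendix A.

**Proposition 5.**

1. *For every $S\subseteq F$, the subgroup $\operatorname{cl}(S)$ is independent, and thus has rank $\dim S$.*
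2. *The intersection of two independent subgroups is independent.*
3. *Let $\phi$ be regular on an independent subgroup $H$. Then $\phi$ is injective on $H$, and $\dim\phi(T)=\dim T$ for all $T\subseteq H$. In particular, a subgroup $L\le H$ is independent if and only if $\phi(L)$ is independent.*

## 4 Equalisers and Overflow Automata

In this section we consider two maps that agree on a subset of full dimension in an independent subgroup $H$. We first show that the subgroup on which they agree is again independent. The iterated intersections in the proof follow the idea used in [16] for homomorphisms with inert images.

**Proposition 6.** *Let $H$ be independent of rank $r$, let $\phi,\psi$ be regular on $H$, and put $E=\{x\in H:\phi(x)=\psi(x)\}$. If $\dim E=r$, then $E$ is independent.*

*Proof.* Choose a finite set $S\subseteq E$ of dimension $r$. Define
$$A_0=H,\qquad A_{k+1}=\{x\in A_k:\phi(x)\in\psi(A_k)\}.$$
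By induction each $A_k$ contains $E$, and so has dimension $r$. Since $\phi(A_{k+1})=\phi(A_k)\cap\psi(A_k)$, induction and Proposition 5(2,3) show that each $A_k$ is independent. Thus each $A_k$ has rank $r$.

By Lemma 3 there is a $k$ with $A_{k+1}=A_k$. Call this subgroup $A$. Then $\phi(A)\subseteq\psi(A)$, so $\theta=(\psi|_A)^{-1}\circ\phi|_A$ is an injective endomorphism of $A$. Its fixed subgroup is $E$.

The subgroups $A\supseteq\theta(A)\supseteq\theta^2(A)\supseteq\cdots$ all have rank $r$ and contain $S$. By Lemma 3 again, $\theta^{m+1}(A)=\theta^m(A)$ for some $m$. Since $\theta$ is injective, it follows that $\theta(A)=A$. Theorem 1 now gives $\operatorname{rk}E\le r=\dim E$. ∎

The subgroup $E$ can be a proper subgroup of $H$, as in Example 12 below. The next proposition shows that this can happen only if $\phi$ and $\psi$ give different lengths to some element of $H$. It is here that positivity is used.

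We need a simple device for counting. Fix a total order on $\Sigma$, and let $X$ be a non-empty set of positive words of the same length. A *fork* of $X$ is a word $\alpha\sigma$, with $\sigma\in\Sigma$, such that for some letter $\tau<\sigma$ both $\alpha\sigma$ and $\alpha\tau$ are prefixes of words in $X$. Forks have the following properties.

- **(F1)** $X$ has exactly $|X|-1$ forks.
- **(F2)** A fork of a non-empty subset of $X$ is a fork of $X$.
- **(F3)** For $\gamma\in\Sigma^*$, the set $X\gamma$ has the same forks as $X$, and the forks of $\gamma X$ are the words $\gamma f$ with $f$ a fork of $X$.

For (F1), note that the prefix tree of $X$ has $|X|$ leaves, and that a node with $k\ge1$ children contributes $k-1$ forks. The other two properties follow directly from the definition.

**Proposition 7.** *Let $H\le F$ be finitely generated, and let $\phi,\psi$ be morphisms that are injective on $H$ and satisfy $\ell(\phi(x))=\ell(\psi(x))$ for all $x\in H$. Suppose that $\phi$ and $\psi$ agree on a finite set $S\subseteq H\cap\Sigma^*$ with $\dim S=\operatorname{rk}H$. Then they agree on $H$.*

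*Proof.* We may assume that $H$ is non-trivial. Write $\Gamma=\Gamma(H)$. For a vertex $q$ of $\Gamma$, put
$$o(q)=\ell(\phi(p))-\ell(\psi(p)),$$
where $p\in F$ labels a path from $q_0$ to $q$. By the hypothesis on lengths, $o(q)$ does not depend on the choice of path.

*The overflow automaton.* We define a labelled graph $\mathcal E$. Each prefix $p$ of a word in $S$ gives a vertex
$$(q,s)=\bigl(q_0\cdot p,\ \psi(p)^{-1}\phi(p)\bigr),$$
where $q_0\cdot p$ is the vertex of $\Gamma$ reached by reading $p$. Different prefixes may give the same vertex. If $pa$ is also a prefix of a word in $S$, there is an $a$-edge from the vertex of $p$ to the vertex of $pa$. We identify edges with the same source and label. This is consistent, because an $a$-edge from $(q,s)$ to $(q',s')$ lies over an $a$-edge of $\Gamma$ from $q$ to $q'$ and satisfies
$$s\,\phi(a)=\psi(a)\,s'. \tag{2}$$

The graph $\mathcal E$ is connected, and every word of $S$ labels a closed path at $(q_0,1)$. Therefore
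$$\beta(\mathcal E)\ge\dim S=\beta(\Gamma). \tag{3}$$
By Lemma 3, the projection $\mathcal E\to\Gamma$ is surjective on vertices and on edges.

We will show that the projection is injective on vertices. It is then an isomorphism, so every $x\in H$ labels a closed path in $\mathcal E$ at $(q_0,1)$. Multiplying the equations (2) along this path gives $\phi(x)=\psi(x)$, as required.

*The fibres.* If $p$ is a prefix of a word in $S$, then $\phi(p)$ and $\psi(p)$ are prefixes of one positive word. Hence, for a vertex $(q,s)$ of $\mathcal E$, the element $s$ is a positive word of length $o(q)$ if $o(q)\ge0$. Otherwise $s^{-1}$ is a positive word of length $-o(q)$. We represent the vertex by this positive word, and let $X_q$ be the set of words representing the vertices over $q$. All words in $X_q$ have the same length.

Let $e$ be an $a$-edge of $\Gamma$ from $q$ to $q'$. Let $Y_e\subseteq X_q$ and $Y'_e\subseteq X_{q'}$ represent the sources and the targets of the edges of $\mathcal E$ over $e$. By (2), the number of these edges is $|Y_e|=|Y'_e|$.

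Suppose that $|Y_e|\ge2$. Then $o(q)$ and $o(q')$ are non-zero. We claim that they have the same sign. Let $y\in Y_e$ and $y'\in Y'_e$ represent the two ends of one edge. If $o(q)>0>o(q')$, then (2) reads $y\,\phi(a)\,y'=\psi(a)$. If $o(q)<0<o(q')$, it reads $\phi(a)=y\,\psi(a)\,y'$. In both cases $y$ is the prefix of length $|o(q)|$ of a fixed word, which contradicts $|Y_e|\ge2$.

Thus (2) gives one of the following equalities between sets of positive words:
$$Y_e\,\phi(a)=\psi(a)\,Y'_e\quad\text{if }o(q),o(q')>0,$$
$$Y_e\,\psi(a)=\phi(a)\,Y'_e\quad\text{if }o(q),o(q')<0.$$
By (F3), the forks $f$ of $Y_e$ correspond bijectively to the forks $f'$ of $Y'_e$, through the relation
$$f=\psi(a)f'\quad\text{if }o(q)>0,\qquad\qquad f=\phi(a)f'\quad\text{if }o(q)<0. \tag{4}$$

*The graph of forks.* Define a labelled graph $Z$ as follows. Its vertices are the pairs $(q,f)$ with $f$ a fork of $X_q$. For each $a$-edge $e$ of $\Gamma$ from $q$ to $q'$, and each fork $f$ of $Y_e$, it has an $a$-edge from $(q,f)$ to $(q',f')$, with $f'$ given by (4). Both ends are vertices of $Z$ by (F2). By (F1) and (3),
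$$\begin{aligned}|V(Z)|-|E(Z)|&=\sum_q(|X_q|-1)-\sum_e(|Y_e|-1)\\&=\beta(\Gamma)-\beta(\mathcal E)\ \le\ 0.\end{aligned} \tag{5}$$

We claim that $Z$ is a forest. By (4) and the corresponding property of $\Gamma$, no two edges of $Z$ with the same label have the same source or the same target. So a cycle in $Z$ through a vertex $(q,f)$, with edges traversed in either direction, would have a non-empty reduced label $x$. This cycle projects to a closed path in $\Gamma$ at $q$, so $x$ is conjugate to a non-trivial element of $H$.

The sign of $o$ is constant along the cycle. Multiplying the equations (4) along it gives $f=\psi(x)f$ if the sign is positive, and $f=\phi(x)f$ if it is negative. Thus $\psi(x)=1$ or $\phi(x)=1$. This contradicts injectivity on $H$, and proves the claim.

A non-empty finite forest has more vertices than edges. By (5), $Z$ is therefore empty. Hence $|X_q|=1$ for every $q$, and the projection $\mathcal E\to\Gamma$ is injective on vertices. ∎

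## 5 D0L and DT0L Systems

A *DT0L system* over $\Sigma$ consists of a word $w\in\Sigma^*$ and a family of morphisms $(g_c)_{c\in C}$, called *tables*, indexed by a finite non-empty set $C$. For $u\in C^*$ define $g_u$ by $g_\varepsilon=\mathrm{id}$ and $g_{uc}=g_c\circ g_u$. Two systems $(w,(g_c))$ and $(w',(h_c))$ are *equivalent* if $g_u(w)=h_u(w')$ for all $u\in C^*$. Taking $u=\varepsilon$ shows that we may assume $w=w'$. A D0L system is a DT0L system with one table.

We first treat regular tables. As for weighted automata, the argument works for any number of them.

**Proposition 8.** *Let $M\le F$ be independent of rank $r\ge1$, and let $w\in M\cap\Sigma^*$. Suppose that all tables $g_c$ and $h_c$ are regular on $M$ and map $M$ into itself. If $g_u(w)=h_u(w)$ for all $u$ of length at most $2r-1$, then $g_u(w)=h_u(w)$ for all $u\in C^*$.*

*Proof.* We may assume that $w$ is non-empty. By Proposition 5(3), every composite of tables is injective on $M$ and preserves the dimension of subsets of $M$. It is therefore regular on every independent subgroup of $M$.

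Put $W_k=\{g_u(w):|u|\le k\}$. The hypothesis implies that
$$g_c(x)=h_c(x)\qquad\text{for all }c\in C\text{ and }x\in W_{2r-2}. \tag{6}$$

*The ascending chain.* We have $1=\dim W_0\le\dim W_1\le\cdots\le r$. So $\dim W_k=\dim W_{k+1}$ for some $k\le r-1$. Put
$$S=W_k,\qquad H_0=M\cap\operatorname{cl}(S).$$
By Proposition 5(1,2), $H_0$ is independent, and its rank is $\dim S\le r$. For each $c$, the sets $g_c(S)\subseteq g_c(H_0)$ have the same dimension. Hence
$$g_c(H_0)\subseteq\operatorname{cl}(g_c(S))\subseteq\operatorname{cl}(W_{k+1})=\operatorname{cl}(S).$$
It follows that $g_c(H_0)\subseteq H_0$.

*The descending chain.* For $j\ge1$ define
$$H_j=\{x\in H_0:\ g_c(g_u(x))=h_c(g_u(x))\text{ for all }c\in C\text{ and }|u|<j\}.$$
Then $H_{j+1}\subseteq H_j$ and $g_c(H_{j+1})\subseteq H_j$ for all $j\ge0$. Moreover, $H_{j+1}$ is the intersection of the equalisers in $H_j$ of the finitely many pairs
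$$(\phi,\psi)=(g_c\circ g_u,\ h_c\circ g_u),\qquad c\in C,\ |u|=j. \tag{7}$$

If $|u|<r$ then $g_u(S)\subseteq W_{2r-2}$. So (6) shows that $S\subseteq H_j$ for all $j\le r$. By induction on $j$, using Propositions 6 and 5(2), the subgroups $H_0,\ldots,H_r$ are all independent of rank $\dim S$.

Let $U_j\subseteq\mathbb Q^\Sigma$ be the rational span of $\pi(H_j)$. Then
$$U_0\supseteq U_1\supseteq\cdots\supseteq U_r.$$
The space $U_0$ has dimension at most $r$, and $U_r$ contains the non-zero vector $\pi(w)$. Hence $U_j=U_{j+1}$ for some $j<r$.

Consider a pair $(\phi,\psi)$ in (7) for this $j$. The map $x\mapsto\ell(\phi(x))-\ell(\psi(x))$ is a homomorphism to $\mathbb Z$, and so is a linear function of $\pi(x)$. It vanishes on $H_{j+1}$. Since $U_j=U_{j+1}$, it vanishes on $H_j$ as well. The morphisms $\phi$ and $\psi$ are injective on $H_j$, and they agree on the set $S$ of positive words, for which $\dim S=\operatorname{rk}H_j$. By Proposition 7 they agree on $H_j$.

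We conclude that $H_j=H_{j+1}$. This subgroup contains $w$, is mapped into itself by every $g_c$, and lies in $H_1$. Thus $g_c(g_u(w))=h_c(g_u(w))$ for all $c$ and $u$. The proposition follows by induction on $|u|$. ∎

For a single table no regularity assumption is needed. The idea is to measure dimensions backwards from the last word known to be common to both sequences. Each initial word that has to be discarded then costs one step and saves at least one dimension.

**Theorem 9.** *Let $g,h:\Sigma^*\to\Sigma^*$ be morphisms, where $|\Sigma|=n$, and let $w\in\Sigma^*$. If $g^i(w)=h^i(w)$ for $0\le i\le2n-1$, then $g^i(w)=h^i(w)$ for all $i\ge0$.*

*Proof.* Put $K=2n-1$ and $w_i=g^i(w)$. Then
$$g(w_i)=h(w_i)=w_{i+1}\qquad(0\le i<K).$$
If $w_K$ is empty there is nothing to prove. Otherwise, put $D_i=\dim\{w_i,\ldots,w_K\}$, so that
$$n\ge D_0\ge D_1\ge\cdots\ge D_K=1.$$
Since $K\ge n$, there is a least $t<K$ with $D_t=D_{t+1}$. Put $r=D_t$. The sequence $D_0,\ldots,D_t$ is strictly decreasing, and therefore $r+t\le n$.

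Define
$$M=\operatorname{cl}\{w_t,\ldots,w_K\}=\operatorname{cl}\{w_{t+1},\ldots,w_K\}.$$
By Proposition 5(1), $M$ is independent of rank $r$. Let $\phi\in\{g,h\}$. The subgroup $\phi(M)$ has rank at most $r$. It contains the set $\{w_{t+1},\ldots,w_K\}$, which has dimension $r$. Hence $\dim\phi(M)=r$, and
$$\phi(M)\subseteq\operatorname{cl}\{w_{t+1},\ldots,w_K\}=M.$$
So $g$ and $h$ are regular on $M$ and map $M$ into itself.

We know that $g^i(w_t)=h^i(w_t)$ for all $i\le K-t$, and
$$K-t=2n-1-t\ \ge\ 2(r+t)-1-t\ \ge\ 2r-1.$$
Proposition 8, applied to $M$ and $w_t$, completes the proof. ∎

**Corollary 10.** *The equivalence problem for D0L systems is in* **P** *and in* $\mathbf{coRNC}^2$. *For inequivalent systems, the first index at which the two sequences differ can be computed in polynomial time.*

*Proof.* First check that the two initial words are equal. The word $g^i(w)$ is generated by a straight-line program with a nonterminal $(a,j)$ for each $a\in\Sigma$ and $0\le j\le i$. Its productions are
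$$(a,0)\to a,\qquad (a,j+1)\to(b_1,j)\cdots(b_m,j)\quad\text{where }g(a)=b_1\cdots b_m,$$
together with a start production that spells out $w$ in the nonterminals $(a,i)$. For $i<2n$ this program has polynomial size and can be constructed in logarithmic space. The same holds for $h^i(w)$.

By Theorem 9 it suffices to apply Theorem 2 to these $2n$ pairs of programs. The tests can be run in parallel. ∎

**Corollary 11.** *Consider two DT0L systems over $n$ letters such that, for each table, the images of the letters do not lie in a subgroup of $F$ of rank less than $n$. If the systems are inequivalent, then they differ on some $u\in C^*$ of length at most $2n-1$. Equivalence of such systems is thus in* **coNP**.

*Proof.* By Proposition 5(1), every table is regular on $F$. Apply Proposition 8 with $M=F$. A guessed word $u$ can be checked with straight-line programs, as in Corollary 10. ∎

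**Example 12.** The following classical example (see [18]) shows that both chains in Proposition 8 are needed. Let $w=ab$ and
$$g(a)=abb,\quad g(b)=aabba,\qquad h(a)=abbaabb,\quad h(b)=a.$$
The two morphisms agree on $ab$ and on $ba$, and hence on $w_0=ab$ and $w_1=abbaabba$.

The words $w_0$ and $w_1$ do not commute, so they do not lie in a cyclic subgroup. By Proposition 5(1) they already have dimension $2$. Thus the ascending chain stops at $H_0=F$, although $g\ne h$. In the descending chain, $U_0=\mathbb Q^2$ and $U_1$ is the line spanned by $(1,1)$.

The word $w_2=g(w_1)$ begins with $abbaabba\cdot aa$. The morphisms agree on the first factor, but $g(aa)$ and $h(aa)$ differ in their fifth letter. The two sequences therefore first differ at index $3=2n-1$.

For $n=2k$, take letters $a_i,b_i$ for $1\le i\le k$, and the initial word $a_1b_1$. For $i<k$, let both tables map $a_i\mapsto a_{i+1}$ and $b_i\mapsto b_{i+1}$. On $a_k$ and $b_k$, let them act as $g$ and $h$ respectively, with the images written in $a_1,b_1$. The first difference then occurs at index $3n/2$.

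The bound of Theorem 9 is thus exact for $n=2$, and within a factor of $4/3$ of optimal for every even $n$. We do not know the best constant for large $n$. ∎

## References

1. Y. Antolín and A. Jaikin-Zapirain. The Hanna Neumann conjecture for surface groups. *Compositio Mathematica* 158, 2022.
2. M. Bestvina and M. Handel. Train tracks and automorphisms of free groups. *Annals of Mathematics* 135, 1992.
3. P. M. Cohn. *Free Ideal Rings and Localization in General Rings*. Cambridge University Press, 2006.
4. K. Čulik II and I. Friš. The decidability of the equivalence problem for D0L-systems. *Information and Control* 35, 1977.
5. W. Dicks and E. Ventura. *The Group Fixed by a Family of Injective Endomorphisms of a Free Group*. Contemporary Mathematics 195, AMS, 1996.
6. A. Ehrenfeucht and G. Rozenberg. Elementary homomorphisms and a solution of the D0L sequence equivalence problem. *Theoretical Computer Science* 7, 1978.
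7. A. Ehrenfeucht and G. Rozenberg. On a bound for the D0L sequence equivalence problem. *Theoretical Computer Science* 12, 1980.
8. R. H. Fox. Free differential calculus I. *Annals of Mathematics* 57, 1953.
9. J. Honkala. A short solution for the HDT0L sequence equivalence problem. *Theoretical Computer Science* 244, 2000.
10. J. Honkala. A new bound for the D0L sequence equivalence problem. *Acta Informatica* 43, 2007.
11. A. Jaikin-Zapirain. Free groups are $L^2$-subgroup rigid. arXiv:2403.09515, 2024.
12. J. Karhumäki. On the equivalence problem for binary D0L systems. *Information and Control* 50, 1981.
13. S. Kiefer, A. S. Murawski, J. Ouaknine, B. Wachter and J. Worrell. On the complexity of the equivalence problem for probabilistic automata. In *FoSSaCS*, 2012. arXiv:1112.4644.
14. D. König and M. Lohrey. Parallel identity testing for skew circuits with big powers and applications. *International Journal of Algebra and Computation* 28, 2018.
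15. A. Lindenmayer. Mathematical models for cellular interactions in development. *Journal of Theoretical Biology* 18, 1968.
16. A. D. Logan. The equalizer conjecture for the free group of rank two. *Quarterly Journal of Mathematics* 73, 2022.
17. W. Plandowski. Testing equivalence of morphisms on context-free languages. In *ESA*, 1994.
18. G. Rozenberg and A. Salomaa. *The Mathematical Theory of L Systems*. Academic Press, 1980.
19. K. Ruohonen. Explicit test sets for iterated morphisms in free monoids and metabelian groups. *Theoretical Computer Science* 330, 2005.
20. K. Ruohonen. D0L sequence equivalence is in P for fixed alphabets. *RAIRO Theoretical Informatics and Applications* 42, 2008.
21. A. Salomaa. D0L equivalence: the problem of iterated morphisms. *Bulletin of the EATCS* 4, 1978.
22. M.-P. Schützenberger. On the definition of a family of automata. *Information and Control* 4, 1961.
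23. J. R. Stallings. Topology of finite graphs. *Inventiones Mathematicae* 71, 1983.
24. M. Takahasi. Note on chain conditions in free groups. *Osaka Mathematical Journal* 3, 1951.
25. W.-G. Tzeng. A polynomial-time algorithm for the equivalence of probabilistic automata. *SIAM Journal on Computing* 21, 1992.
26. E. Ventura. Fixed subgroups in free groups: a survey. In *Contemporary Mathematics* 296, AMS, 2002.

## A Proofs of Section 3

*Proof of Proposition 5.*

(1) Let $r=\dim S$, and choose $S_0\subseteq S$ with $r$ elements and dimension $r$. The subgroup generated by $S_0$ has rank $r$. By Lemma 3 there is a maximal subgroup $H$ among those of rank $r$ that contain $S_0$. Since $r=\dim S_0\le\dim H\le\operatorname{rk}H=r$, the subgroup $H$ is independent, and $H\subseteq\operatorname{cl}(S_0)=\operatorname{cl}(S)$.

Conversely, let $x\in\operatorname{cl}(S)$. The subgroup $H'=\langle H,x\rangle$ has dimension $r$, and its rank is $r$ or $r+1$. In the second case $H'$ is not independent, so by Theorem 4 it lies in a subgroup of rank at most $r$. That subgroup contains $S_0$, and so has rank exactly $r$. In both cases $H'$ lies in a subgroup of rank $r$, and maximality of $H$ gives $x\in H$. Hence $\operatorname{cl}(S)=H$.

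(2) Let $H$ and $H'$ be independent. By Theorem 4, for every subgroup $L$ we have
$$\operatorname{rk}(H\cap H'\cap L)\le\operatorname{rk}(H'\cap L)\le\operatorname{rk}L.$$
Taking $L=F$ shows that $H\cap H'$ is finitely generated. It is inert, and therefore independent.

(3) We have $\operatorname{rk}H=\dim\phi(H)\le\operatorname{rk}\phi(H)\le\operatorname{rk}H$. So $\phi(H)$ is independent of the same rank as $H$. By the Hopf property, $\phi$ restricts to an isomorphism $H\to\phi(H)$.

Let $T\subseteq H$. By (1) and (2), the subgroup $H\cap\operatorname{cl}(T)$ is independent, and its rank is $\dim T$. No subgroup containing $T$ has smaller rank. Thus $\dim T$ is the least rank of a subgroup of $H$ containing $T$. In the same way, $\dim\phi(T)$ is the least rank of a subgroup of $\phi(H)$ containing $\phi(T)$. These two numbers are equal, because $\phi:H\to\phi(H)$ is an isomorphism.

The last assertion follows, since $\phi$ preserves both the rank and the dimension of every subgroup of $H$. ∎
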